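\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\st}{\mathsf t}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ep}{\varepsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}

\title{Arctic curves for interacting lozenge tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

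\begin{document}

\begin{abstract}
We study random lozenge tilings of a large hexagon, weighted by a local interaction. Without interaction the six corners freeze, and the frozen boundary converges to the inscribed ellipse. We prove an arctic curve theorem that does not require the interacting model to be exactly solvable or monotone. For every sufficiently weak interaction of finite range, the frozen boundary converges, away from a thin neighborhood of the sides of the hexagon, to deterministic convex arcs close to the ellipse. For the plaquette interaction the entire frozen boundary converges, at small negative and at all nonnegative couplings. At nonnegative couplings we also prove a large deviation principle for it. The proof extends the comparison of layers through a Boltzmann factor, used by Hegde and Yang \cite{HY} for open ASEP, from two layers to a macroscopic number of layers.
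\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}
A uniformly random lozenge tiling of a large hexagon is frozen near the corners and disordered in the middle. The interface between these regions, called the arctic curve, converges to the inscribed ellipse \cite{CLP,Joh}. Similar theorems hold for the Aztec diamond \cite{JPS}, for lozenge tilings of polygons \cite{AH}, and for the domain-wall six-vertex model \cite{Agg,Arc}. All of these models are exactly solvable, and the proofs depend on this.

Does the arctic curve survive a generic local perturbation of the weights? Such interacting dimer models have been analyzed in their disordered phase on the torus \cite{GMT1,GMT2}. Their frozen boundaries have been studied numerically \cite{Ste}, but we know of no limit theorem for them outside the solvable cases. There are two obstacles. The variational principle does not see $o(N)$ lattice paths, so it cannot locate the region that is exactly frozen. Moreover, without monotonicity the surface tension is not known to be strictly convex, so the limit shape itself is not known to be unique.

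In this paper we answer the question for the hexagon. We show that a dilute family of paths cannot protrude into a frozen corner. Together with ordinary convexity of the surface tension, this forces all possible limit shapes to have the same frozen boundary, and it forces the microscopic frozen boundary to converge to that curve.

\subsection{Definition of the model}
Fix positive integers $\sa,\sbb,\scc$. Let $\mathcal H_N$ be the hexagon in the triangular lattice with side lengths $\sa N,\sbb N,\scc N$. A \emph{window} is a regular hexagon of side $R$ centered at a lattice vertex. An \emph{interaction of range $R$} is a real function $V$ of the set of lozenges contained in a window, the same for all translates. We write $\|V\|=\max|V|$. A tiling $\omega$ of $\mathcal H_N$ has probability
\[
\PP_N(\omega)=\frac{e^{\mathcal E(\omega)}}{Z},\qquad \mathcal E(\omega)=\sum_{\text{windows }W\subset\mathcal H_N}V(\omega|_W).
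\]
The standard example is the \emph{plaquette model}, in which $R=1$ and $\mathcal E=\lambda F$. Here $\lambda\in\mathbb R$, and $F(\omega)$ is the number of unit hexagons that are tiled by three lozenges and can therefore be flipped.

Set $\st=\sa+\sbb$, $T=\st N$ and $M=\scc N$. Following two of the three types of lozenges identifies a tiling with a family of Bernoulli paths $x_1>\dots>x_M$ on $\{0,\dots,T\}$:
\[
x_i(t+1)-x_i(t)\in\{0,1\},\qquad x_i(0)=1-i,\qquad x_i(T)=\sa N+1-i.
\]
We call the steps \emph{flat} and \emph{up}, and we interpolate the paths linearly. The region above $x_1$ contains only the third type of lozenge. It is the frozen region of the top corner, and its rescaled boundary is
\[
X_N(t)=x_1(Nt)/N,\qquad t\in[0,\st].
\]
This function belongs to the compact set $\mathcal C$ of nondecreasing $1$-Lipschitz functions $f$ with $f(0)=0$ and $f(\st)=\sa$, which we give the supremum norm. The largest element of $\mathcal C$ is $w(t)=\min(t,\sa)$, whose graph is the upper boundary of the hexagon. Let $\ff_0\in\mathcal C$ be the classical curve, which follows $w$ except along the arc of the inscribed ellipse that faces the top corner.

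A path has a \emph{kink} at time $t$ if its two steps adjacent to $t$ differ. A kink is a \emph{peak} if the up step comes first, and a \emph{valley} otherwise. Exchanging the two steps moves one point of the path, and the kink is \emph{blocked} if the new site is occupied. In that case the blocking path has a kink of the same kind at time $t$. The statistic $F$ is the number of unblocked kinks.

\subsection{The arctic curve theorem}
We state the results for the top corner. Their hypotheses are invariant under the symmetries of the lattice, so they apply to all six corners.

\begin{theorem}\label{thm:weak}
For every $R$ and $\ep>0$ there is $\lambda_0>0$ with the following property. For every interaction $V$ of range $R$ with $\|V\|\le\lambda_0$, there is a deterministic concave function $\ff\in\mathcal C$ with $\|\ff-\ff_0\|_\infty\le2\ep$ such that, for each $\delta>0$, some $c>0$ and all large $N$,
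\begin{align}
\PP_N\big(X_N(t)>\ff(t)+\delta\text{ for some }t\big)&\le e^{-cN},\label{eq:out}\\
\PP_N\big(X_N(t)<\min(\ff(t),w(t)-\ep)-\delta\text{ for some }t\big)&\le e^{-cN^2}.\label{eq:in}
\end{align}
\end{theorem}

Thus $X_N$ converges to $\ff$ wherever $\ff$ is at least $\ep$ below the boundary of the hexagon. For the plaquette model there is no exceptional region, and positive couplings need not be small.

\begin{theorem}\label{thm:plaq}
There is $\lambda_*>0$ such that the following holds for the plaquette model with any $\lambda\ge-\lambda_*$. There is a deterministic concave function $\ff=\ff_\lambda\in\mathcal C$ for which \eqref{eq:out} and \eqref{eq:in} hold with $\ep=0$. Moreover $\ff_\lambda(\sa)<\sa$, so the frozen corner has positive limiting area.
\end{theorem}

For the last result, let $e^{\Lambda(\theta)}$ be the largest eigenvalue of the matrix below, and define $\sigma$ and $\mathcal L$ by
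\begin{equation}\label{eq:matrix}
\begin{pmatrix}1&e^{\lambda+\theta}\\ e^{\lambda}&e^{\theta}\end{pmatrix},\qquad
\sigma(p)=\inf_{\theta\in\mathbb R}\big(\Lambda(\theta)-p\theta\big),\qquad
\mathcal L(f)=\int_0^{\st}\sigma(f'(t))\,dt.
\end{equation}

\begin{theorem}\label{thm:ldp}
In the plaquette model with $\lambda\ge0$, the sequence $X_N$ satisfies the large deviation principle in $\mathcal C$ at speed $N$. The good rate function is $\mathcal L(\ff_\lambda)-\mathcal L(f)$ if $f\ge\ff_\lambda$, and $+\infty$ otherwise.
\end{theorem}

\begin{remark}
The proof identifies the curve. In Theorem \ref{thm:plaq}, and in Theorem \ref{thm:weak} away from the sides, it is the boundary of the top facet of \emph{every} minimizer of the variational problem. See Proposition \ref{prop:main}. We do not obtain a closed formula for it.
\end{remark}

\begin{remark}
Near the sides the paths are almost straight and their entropic repulsion is weak. A fixed attraction between parallel straight paths may then dominate. This is the reason for $\ep$ in Theorem \ref{thm:weak}, and we do not know whether it can be removed for general $V$.
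\end{remark}

\subsection{Related works}
For uniform tilings, the variational principle is due to Cohn, Kenyon and Propp \cite{CKP}. Lammers and Tassy \cite{LT} proved it for Lipschitz height functions with general interactions, and they proved strict convexity of the surface tension under a monotonicity assumption. We use only their first result. Giuliani, Mastropietro and Toninelli \cite{GMT1,GMT2} proved Gaussian height fluctuations for weakly interacting dimers on the square lattice. The plaquette interaction on that lattice is studied in \cite{Alet}.

The closest results on frozen boundaries of interacting paths concern the six-vertex model. Its domain-wall arctic curve was predicted in \cite{CP}, and Colomo and Sportiello \cite{CS} rederived it by the tangent method. Aggarwal \cite{Agg} made this method rigorous at the ice point, using monotonicity and an exact boundary formula. The limit shape and the edge statistics at the ice point were recently obtained in \cite{BO,Liao}. The paper \cite{Arc} proves an arctic curve theorem, tail bounds and a large deviation principle for the outermost path of the domain-wall model. Theorem \ref{thm:ldp} says that the outermost path pays the cost of a single free path outside the arctic curve. This is the assumption behind the tangent method, proved here for a model with no known exact solution.

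\subsection{Method of proof}
We start from the mechanism by which Hegde and Yang \cite{HY} transferred a large deviation principle from open TASEP to open ASEP. They write the law of two ordered layers as a reference law times a Boltzmann factor. Bounding this factor gives upper bounds. Resampling the layers so that they stay far apart, where the factor is trivial (see also \cite{ACH}), gives matching lower bounds.

Our layers are the paths that cross a given line near the frozen boundary, and the reference law is that of independent Markov chains. Three changes are needed.

First, the Boltzmann factor can be exponentially large. We show that it is compensated by the constraint that the paths avoid each other. That entropic repulsion can beat a weak attraction is familiar from \cite{IST}, and we need a version that is uniform in the number of paths. Second, monotone couplings are unavailable, so we separate the layers by placing them in explicit disjoint corridors. Third, the number $K$ of layers may be of order $N$. Separating them costs $o(KN)$ when $K/N$ is small, whereas a macroscopic bulge costs order $N$ per layer. An iteration in the style of De Giorgi then shows that if few paths cross a line, no path crosses a slightly higher line. This is a discrete counterpart of the nondegeneracy estimates for free boundaries in \cite{AC}.

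Uniqueness of the curve follows from the same estimate. Suppose that one minimizer protruded further than another. Mixing a small amount of the first into the second would give a minimizer with a dilute protrusion, which is impossible.

\subsection*{Outline of the rest of the paper}
Section \ref{sec:layers} sets up the layer representation, states the two key estimates, and carries out the iteration. Section \ref{sec:sep} proves the key estimates. Section \ref{sec:proof} proves the theorems.

\section{The layer representation}\label{sec:layers}
Throughout, $J$ is a compact subinterval of $(0,1)$. Unless stated otherwise, positive constants $C,c$ depend only on $\sa,\sbb,\scc,R,J$, on an upper bound for $\|V\|$, and on the constant in Definition \ref{def:nb}. The \emph{point} $(i,t)$ is located at the site $(t,x_i(t))$. Distances between sites are measured in the maximum norm.

\subsection{Local energies and the reference walk}

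\begin{lemma}\label{lem:local}
There are an integer $L\ge1$ and a constant $C_R$, depending only on $R$, numbers $\varphi(i,t)=\varphi(i,t;\omega)$, and a function $v$ on $\{0,1\}^{2L}$, such that $|\varphi|,|v|\le C_R\|V\|$ and the following hold.
\begin{enumerate}
\item The difference $\mathcal E(\omega)-\sum_{i,t}\varphi(i,t)$ does not depend on $\omega$.
\item The number $\varphi(i,t)$ is determined by the site of $(i,t)$ and by the occupied sites and steps within distance $L$ of it.
\item If neither another path nor $\partial\mathcal H_N$ comes within distance $L$ of $(i,t)$, then $\varphi(i,t)=v(i,t)$, the value of $v$ on the steps of $x_i$ during $[t-L,t+L]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtract from $V$ its value on a window that meets no path. There is $r=r(R)$ such that a window can now contribute only if some point lies within distance $r$ of its center. Share its contribution equally among those points, and let $\varphi(i,t)$ be the total received by $(i,t)$. Define $v$ in the same way for a single path in the plane, and take $L$ large in terms of $r$.
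\end{proof}

For the plaquette model we always take $L=1$, $\varphi=\lambda\one\{\text{unblocked kink}\}$ and $v=\lambda\one\{\text{kink}\}$.

\begin{lemma}\label{lem:chain}
For each $p\in J$ there are numbers $\theta,\Lambda$ and a Markov chain of order $2L-1$ with steps $\xi_1,\xi_2,\ldots\in\{0,1\}$, law $\bP$ and partial sums $S_m$, with the following properties. The stationary mean of a step is $p$. Given the past, each value of the next step has probability at least $c_0>0$. Finally,
\begin{equation}\label{eq:chain}
\log\bP(\xi_1,\dots,\xi_m)=\sum_{k=0}^{m-2L}v(\xi_{k+1},\dots,\xi_{k+2L})+\theta S_m-m\Lambda+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Consider the transfer matrix on $\{0,1\}^{2L-1}$ in which appending $\xi$ to a state $s$ has weight $e^{v(s,\xi)+\theta\xi}$. Let $e^{\Lambda(\theta)}$ be its Perron eigenvalue. Since $|\Lambda(\theta)-\log(1+e^\theta)|\le\max|v|$, the smooth function $\Lambda(\theta)-p\theta$ attains its minimum at a value $\theta$ that is bounded uniformly for $p\in J$.

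For this $\theta$, the entries of the $(2L-1)$th power of the matrix are bounded above and below. Hence so are the ratios of the entries of the Perron vector. The Doob transform, started from the zero state, has all the stated properties, because its stationary mean is $\Lambda'(\theta)=p$.
\end{proof}

\subsection{The Boltzmann factor}

\begin{definition}\label{def:frame}
A \emph{piece} is a pair $\pi=(i,[s,s'])$ with integers $0\le s<s+2\le s'\le T$. A \emph{frame} consists of a tiling $\omega^0$, a line $\ell(t)=pt+u$ with $p\in J$, an integer $K$, and $n$ pieces with indices $i\le K$. Pieces with the same index must have disjoint interiors. A point $(i,t)$ is \emph{free} if $t$ is interior to a piece with index $i$, and \emph{fixed} otherwise. We require:
\begin{enumerate}
\item[(F1)] the time interval of a piece with index $i\ge2$ is contained in that of a piece with index $i-1$;
\item[(F2)] if some point at time $t$ is free, then all fixed points of $\omega^0$ at time $t$ lie weakly below $\ell$.
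\end{enumerate}
A \emph{filling} is a tiling that agrees with $\omega^0$ at every fixed point.
\end{definition}

Given a frame, we also write $\bP$ for the law under which the pieces are independent copies of the walk of Lemma \ref{lem:chain}. Each walk starts at the initial point of its piece and has a free endpoint. For a filling $\omega$, let $\bP(\omega)$ be the probability that the walks produce it.

Let $\cI(\omega)$ be the number of fixed points within distance $L$ of a free point. The initial points of the pieces are among them, so $n\le\cI(\omega)$. Call a free point \emph{deep} if no fixed point lies within distance $L$ of it. The \emph{Boltzmann factor} is
\[
B(\omega)=\exp\sum_{(i,t)\text{ deep}}\big(\varphi(i,t)-v(i,t)\big).
\]
Let $\chi(\omega)$ be the number of free points within distance $L$ of $\partial\mathcal H_N$ or of a free point of another path. By Lemma \ref{lem:local},
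\begin{equation}\label{eq:chi}
|\log B|\le2C_R\|V\|\,\chi.
\end{equation}

\begin{lemma}\label{lem:rep}
For every frame there is $\Xi>0$ such that every filling satisfies
\[
\PP_N(\omega)=\Xi\,\bP(\omega)\,B(\omega)\,e^{O(\cI(\omega))}.
\]
\end{lemma}

\begin{proof}
At a fixed point, $\varphi$ takes the same value in all fillings that have no free point within distance $L$ of it. So the fixed points contribute a constant plus $O(\cI)$ to $\mathcal E$. At most $C\cI$ free points are not deep. The deep points contribute $\log B+\sum v(i,t)$. The lengths and displacements of the pieces are the same in all fillings. Hence, by \eqref{eq:chain}, the last sum equals $\log\bP(\omega)$ plus a constant plus $O(\cI)$.
\end{proof}

\begin{definition}\label{def:nb}
The interaction is \emph{non-binding on $J$} if there is a constant $C$ such that, for every $N$ and every frame,
\[
\sum_{\text{fillings }\omega}\bP(\omega)B(\omega)^2\le C^n.
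\]
\end{definition}

\subsection{The key estimates}
The next two propositions are proved in Section \ref{sec:sep}.

\begin{proposition}\label{prop:nb}
\begin{enumerate}
\item Given $R$ and $J$, there is $\lambda_1\in(0,1]$ such that all interactions of range $R$ with $\|V\|\le\lambda_1$ are non-binding on $J$, with a common constant.
\item The plaquette interaction with $\lambda\ge-1/7$ is non-binding on every $J$.
\end{enumerate}
\end{proposition}

Call a piece $\pi$ \emph{high} if one of its endpoints lies strictly above $\ell$, and \emph{low} otherwise. If $\pi$ is high, let $d_\pi$ be its length. If it is low, let $d_\pi$ be the larger of the vertical distances from its endpoints to $\ell$. The piece $(i,[s,s'])$ \emph{deviates by $y$} if
\[
|x_i(t)-x_i(s)-p(t-s)|\ge y\quad\text{for some }t\in[s,s'].
\]
Let $\Omega^+$ be the set of fillings that keep strictly above $\ell$ every free point that is strictly above $\ell$ in $\omega^0$.

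\begin{proposition}\label{prop:key}
Let the interaction be non-binding on $J$, and fix a frame. Let $A$ be the set of fillings with $\cI\le I$ in which at least $K'$ pieces deviate by $y$. Then for every integer $g\ge2L$,
\[
\frac{\PP_N(A)}{\PP_N(\Omega^+)}\le\exp\Big(C\Big[I+\sum_\pi d_\pi+nKg+\frac{KT}{\sqrt g}\Big]-\frac{cK'y^2}{T}\Big).
\]
\end{proposition}

For fixed $p$, let $\cK(u)$ be the number of paths such that $x_i(t)>pt+u$ for some $t$.

\begin{corollary}\label{cor:clean}
Let the interaction be non-binding on $J$. There is $c_1\in(0,1]$ with the following property. Let $p\in J$, $\delta\in(0,1)$, $\kappa=c_1\delta^7$ and $\eta>0$. Then for some $c'>0$, all large $N$ and all $u\ge\max(0,\sa N-pT)$,
\begin{align}
\PP_N\big(\cK(u)\le\kappa N,\ \cK(u+6\delta N)\ge\eta N\big)&\le e^{-c'N^2},\label{eq:macro}\\
\PP_N\big(\cK(u)\le\kappa N,\ \cK(u+6\delta N)\ge1\big)&\le e^{-c'N}.\label{eq:micro}
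\end{align}
The constant $c_1$ is uniform over the interactions in Proposition \ref{prop:nb}(1).
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:clean} assuming Proposition \ref{prop:key}]
\textbf{Step 1.} We show that for $y\ge4L$ and real numbers $1\le K\le y$ and $K'>0$,
\begin{equation}\label{eq:one}
\PP_N\big(\cK(u)\le K,\ \cK(u+2y)\ge K'\big)\le y\exp\big(CKN(K/y)^{1/3}-cK'y^2/N\big).
\end{equation}
For an integer $m\in[2L,y]$, let $\nu(m)$ be the number of points with $x_i(t)-pt-u\in(m-2L,m]$. If $\cK(u)\le K$, all these points belong to the first $K$ paths. Each point is counted for at most $2L$ values of $m$. So for some $m$,
\begin{equation}\label{eq:pigeon}
\cK(u+m)\le K\quad\text{and}\quad\nu(m)\le I:=4LK(T+1)/y.
\end{equation}

Fix $m$, set $\ell(t)=pt+u+m$, and condition on all points $(i,t)$ lying weakly below $\ell$, together with their sites. This conditioning decides whether \eqref{eq:pigeon} holds, and we assume that it does. By the assumption on $u$, all paths start and end below $\ell$. Take their excursions above $\ell$ as the pieces. They are nested because the paths are ordered, so they form a frame. The conditioning event is exactly $\Omega^+$.

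On $\Omega^+$ we have $n\le\cI\le\nu(m)\le I$, and $d_\pi\le1$ for all pieces. Any path that exceeds $pt+u+2y$ has a piece that deviates by $y$. Apply Proposition \ref{prop:key} with $g=2L\lceil(y/K)^{2/3}\rceil$. The bracket is at most
\[
C\big(K^2gT/y+KT/\sqrt g\big)\le CKN(K/y)^{1/3}.
\]
Averaging over the conditioning and summing over $m$ proves \eqref{eq:one}.

\smallskip\noindent\textbf{Step 2.} Define
\[
K_j=2^{-7j}\kappa N,\qquad y_j=2^{-j}\delta N,\qquad u_0=u,\qquad u_{j+1}=u_j+2y_j,\qquad j_*=\lfloor\tfrac19\log_2N\rfloor.
\]
Then $u_j\le u+4\delta N$. For large $N$ and $j\le j_*$, we may apply \eqref{eq:one} at $u_j$ with $(K,K',y)=(K_j,K_{j+1},y_j)$. The exponent is
\[
2^{-2j}\delta^2K_jN\,\big(Cc_1^{1/3}-2^{-7}c\big).
\]
Fix $c_1$ so that the last factor is negative. Then
\begin{equation}\label{eq:stepj}
\PP_N\big(\cK(u_j)\le K_j,\ \cK(u_{j+1})>K_{j+1}\big)\le N\exp\big(-c\,2^{-9j}\delta^9N^2\big).
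\end{equation}
A bounded number of steps reaches $K_j<\eta N$, which proves \eqref{eq:macro}.

For $j\le j_*$, the right side of \eqref{eq:stepj} is at most $Ne^{-c\delta^9N}$. Also, $K_{j_*}$ is of order $N^{2/9}$. Apply \eqref{eq:one} once more, at $u_{j_*}$, with $K=K_{j_*}$, $K'=1$ and $y=\delta N$. The exponent is $O(N^{26/27})-c\delta^2N$. Adding these bounds proves \eqref{eq:micro}.
\end{proof}

\section{Proof of the key estimates}\label{sec:sep}

\subsection{Estimates for the reference walk}

\begin{lemma}\label{lem:walk}
From any initial state, the chain of Lemma \ref{lem:chain} satisfies
\begin{align}
\bP\Big(\max_{k\le m}|S_k-pk|\ge y\Big)&\le Ce^{-cy^2/m},\label{eq:azuma}\\
\bP(S_g=d)&\ge e^{-C\sqrt g}\qquad\text{for integers }g\ge1\text{ and }d\text{ with }|d-pg|<1.\label{eq:hit}
\end{align}
\end{lemma}

\begin{proof}
The chain satisfies a uniform Doeblin condition, so its Poisson equation has a bounded solution. Thus $S_k-pk$ is a martingale with bounded increments plus a bounded term. Azuma's inequality gives \eqref{eq:azuma}.

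For bounded $g$, the probability in \eqref{eq:hit} is at least $c_0^g$. For large $g$, put $k=\lceil C_1\sqrt g\rceil$. By \eqref{eq:azuma}, we have $|S_{g-k}-p(g-k)|\le C_2\sqrt g$ with probability at least $1/2$. If $C_1$ is large in terms of $C_2$ and $J$, this implies $0\le d-S_{g-k}\le k$. The last $k$ steps then reach $d$ with probability at least $c_0^k$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nb}}
Let $\cN$ be the event, under $\bP$, that pieces with different indices have no site in common. Every filling belongs to $\cN$.

\begin{proof}[Proof of part (1)]
Assume $\|V\|\le1$. By \eqref{eq:chi}, it suffices to find $\beta=\beta(R,J)>0$ such that
\begin{equation}\label{eq:moment}
\bE\big[\one_{\cN}\,e^{\beta\chi}\big]\le C^n.
\end{equation}
Write $\chi\le\chi_1+\chi_2$, where $\chi_1$ counts the free points close to a free point of another path and $\chi_2$ counts those close to $\partial\mathcal H_N$. By the Cauchy--Schwarz inequality we can treat the two terms separately.

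Put $D=2L$. Call two pieces \emph{eligible at time $t$} if both cover $[t,t+D]$ and their distance at time $t$ is at most $D$. Let $m_t$ be the largest number of disjoint eligible pairs. A point counted by $\chi_1$ either belongs to an eligible pair at its time, or lies within distance $CL$ of an endpoint of a piece. On $\cN$ the free points occupy distinct sites, so
\[
\chi_1\le Cn+C\sum_tm_t .
\]

Condition on the walks up to time $t$. An eligible pair meets by time $t+D$ if the lower walk makes $D$ up steps and the upper walk makes $D$ flat steps. This has probability at least $c_0^{2D}$, independently for disjoint pairs. So the conditional probability of no meeting during $[t,t+D]$ is at most $e^{-\gamma m_t}$, where $e^{-\gamma}=1-c_0^{2D}$. Iterating this bound along a residue class $r$ modulo $D$ gives
\[
\bE\Big[\one_{\cN}\exp\Big(\gamma\sum_{t\equiv r}m_t\Big)\Big]\le1 .
\]
H\"older's inequality over the $D$ classes yields $\bE[\one_{\cN}\exp(\gamma D^{-1}\sum_tm_t)]\le1$. This handles $\chi_1$.

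The two vertical sides of the hexagon contribute at most $Cn$ to $\chi_2$. The other four sides have slope $0$ or $1$. Relative to a line of such a slope, a walk moves monotonically, and at each step it moves with conditional probability at least $c_0$. Its time within a bounded distance of the line is therefore dominated by a sum of boundedly many geometric variables. Since the pieces are independent, $\bE e^{\beta\chi_2}\le C^n$ for small $\beta$. This proves \eqref{eq:moment}.
\end{proof}

\begin{proof}[Proof of part (2)]
If $\lambda\ge0$, then $\varphi\le v$ and so $B\le1$. Suppose $-1/7\le\lambda<0$. We treat $p\le1/2$. The other case follows by exchanging the roles of up and flat steps.

The transfer matrix is \eqref{eq:matrix}, and $\theta\le0$. An up step has probability $e^{\theta-\Lambda(\theta)}$ after an up step, and probability $1-e^{-\Lambda(\theta)}$ after a flat step. Since $0\le\Lambda'\le1$ and $e^{\Lambda(0)}=1+e^\lambda$, both probabilities are at most $\rho:=(1+e^\lambda)^{-1}$.

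Let $Y$ count the occasions on which two pieces at adjacent sites step up simultaneously. A blocked kink at a deep point begins or ends with such a common step, and each common step accounts for at most two blocked kinks. Hence
\[
B^2\le e^{4|\lambda|Y}\le\rho^{-Y},
\]
where we used $e^{4/7}<1+e^{-1/7}$.

Condition on the walks up to time $t$. Divide the pieces covering $[t,t+1]$ into maximal groups that occupy consecutive sites. A group avoids a collision only if the pieces that step up are its top $j$ members, for some $j\ge0$. For $j\ge1$ this outcome adds $j-1$ to $Y$. Its probability, multiplied by $\rho^{-(j-1)}$, is at most the probability that member $j$ is the lowest one to step up. These events are disjoint from each other and from the outcome $j=0$. So one time step does not increase the conditional expectation of $\rho^{-Y}\one\{\text{no collision so far}\}$. It follows that $\bE[\one_{\cN}\rho^{-Y}]\le1$.
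\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
We may assume that $A$ is nonempty, so that $n\le I$.

\begin{proof}
\textbf{Step 1: the upper bound.} By \eqref{eq:azuma} and independence, the $\bP$-probability that at least $K'$ pieces deviate by $y$ is at most $C^ne^{-cK'y^2/T}$. Lemma \ref{lem:rep}, the Cauchy--Schwarz inequality and Definition \ref{def:nb} give
\begin{equation}\label{eq:upper}
\PP_N(A)\le\Xi\exp\big(CI-cK'y^2/T\big).
\end{equation}

\smallskip\noindent\textbf{Step 2: separated fillings.} Let $x_i^0$ be the paths of $\omega^0$. For a piece $\pi=(i,[s,s'])$, the highest Bernoulli path with the prescribed endpoints is
\[
\bar x_\pi(t)=\min\big(x_i^0(s)+t-s,\ x_i^0(s')\big).
\]
If $\pi'$ has index $i+1$ and its time interval lies in that of $\pi$, then $\bar x_\pi>\bar x_{\pi'}$ on the smaller interval. This follows by comparing the two terms of the minimum separately, using $x^0_i>x^0_{i+1}$.

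For a low piece,
\[
\bar x_\pi(t)-\ell(t)\ge\min\big((1-p)(t-s),\,p(s'-t)\big)-d_\pi .
\]
Choose $C_3$ so that the right side exceeds $5Kg$ at all times at distance at least $C_3(d_\pi+Kg)$ from both $s$ and $s'$. Pack this range of times with as many consecutive intervals of length $g$ as possible, and call them \emph{blocks}. High pieces have no blocks. The total number of steps of pieces outside blocks is at most
\[
CQ,\qquad\text{where } Q=\sum_\pi d_\pi+nKg .
\]

Let $z_i^0(t)=\lfloor\ell(t)\rfloor+4g(K+1-i)$. Let $z_i$ be any Bernoulli path that agrees with $z_i^0$ outside the interiors of the blocks of path $i$. Then $|z_i-z_i^0|\le g$, so
\begin{equation}\label{eq:corridor}
z_i\ge z_{i+1}+2g,\qquad\lfloor\ell\rfloor+3g\le z_i\le\ell+5Kg .
\end{equation}
Fill each high piece with $\bar x_\pi$, and each low piece with $\min(\bar x_\pi,z_i)$. These are Bernoulli paths with the correct endpoints, and they equal $z_i$ on the blocks.

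We check that the result is a tiling. If a piece with index $i\ge2$ is high, then by (F2) no point is free at the time of its high endpoint. That time is therefore an endpoint of the enclosing piece with index $i-1$, which is also high. Together with \eqref{eq:corridor} and the ordering of the paths $\bar x_\pi$, this shows that free points are correctly ordered among themselves.

Next, suppose that $(i,t)$ is free and $(i',t)$ is fixed. By (F1) we have $i'>i$. By (F2) we have $x^0_{i'}(t)\le\ell(t)<z_i(t)$, and also $x^0_{i'}(t)<x^0_i(t)\le\bar x_\pi(t)$. So these two points are correctly ordered too. Finally, every free point lies at least as high as $\min(x_i^0,z_i)$. Hence the filling belongs to $\Omega^+$.

\smallskip\noindent\textbf{Step 3: the weight of these fillings.} Outside the blocks, the steps are prescribed and each has conditional probability at least $c_0$. In each of the at most $KT/g$ blocks only the displacement is prescribed. By \eqref{eq:hit}, the constructed fillings have total $\bP$-probability at least
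\[
\exp\big(-CQ-CKT/\sqrt g\big).
\]

Since $g\ge2L$, the inequalities \eqref{eq:corridor} and condition (F2) show that a block point is at distance more than $L$ from all fixed points and from all block points of other paths. Each $z_i$ stays within $g+1$ of a line of slope $p\in J$. So the blocks of any one piece spend at most $Cg$ units of time within distance $L$ of $\partial\mathcal H_N$. Every other contribution to $\cI$ or $\chi$ is within distance $L$ of a free point outside the blocks. Thus $\cI+\chi\le CQ$ for all the constructed fillings. By Lemma \ref{lem:rep} and \eqref{eq:chi},
\[
\PP_N(\Omega^+)\ge\Xi\exp\big(-CQ-CKT/\sqrt g\big).
\]
Dividing \eqref{eq:upper} by this bound completes the proof.
\end{proof}

\section{Proof of the arctic curve theorem}\label{sec:proof}

\subsection{Results on the variational principle}
Define the height function
\[
h_N(t,x)=N^{-1}\#\{i:x_i(Nt)>Nx\},\qquad (t,x)\in[0,\st]\times\mathbb R .
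\]
It is within $O(1/N)$ of the compact convex set $\mathcal X$ of Lipschitz functions satisfying
\[
0\le\partial_th\le-\partial_xh\le1,\qquad h(0,x)=\min(\scc,(-x)_+),\qquad h(\st,x)=\min(\scc,(\sa-x)_+).
\]
For $h\in\mathcal X$, put
\[
f_h(t)=\inf\{x:h(t,x)=0\},\qquad\psi_h(p)=\max_t\big(f_h(t)-pt\big).
\]
Then $f_h\in\mathcal C$, and $h(t,x)>0$ exactly when $x<f_h(t)$. Also $\psi_h(p)\ge\max(0,\sa-p\st)$.

\begin{theorem}[Lammers--Tassy \cite{LT}]\label{thm:LT}
For every interaction of finite range, $h_N$ satisfies the large deviation principle at speed $N^2$ in the supremum norm. The rate function is infinite outside $\mathcal X$. On $\mathcal X$ it equals, up to an additive constant, the integral over the hexagon of a convex function of $\nabla h$.
\end{theorem}

This is the large deviation principle of \cite{LT} for integer-valued Lipschitz height functions, which does not assume monotonicity. The boundary data of the hexagon are not taut. The choice of windows near the boundary changes $\mathcal E$ by $O(N)$ and is irrelevant at speed $N^2$.

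Let $\cM$ be the zero set of the rate function. It is nonempty, compact and \emph{convex}. For every $\eta>0$ there is $c>0$ such that, for large $N$,
\begin{align}
\PP_N\big(\operatorname{dist}(h_N,\cM)\ge\eta\big)&\le e^{-cN^2},\label{eq:M1}\\
\PP_N\big(\|h_N-h\|_\infty<\eta\big)&=e^{-o(N^2)}\qquad\text{for each }h\in\cM.\label{eq:M2}
\end{align}
These statements and all our estimates remain valid, with the same $\cM$, if the number of paths is $\scc N-1$.

\begin{theorem}[\cite{CLP,CKP}]\label{thm:CLP}
For $V=0$, the set $\cM$ consists of a single function $h_0$, and $f_{h_0}=\ff_0$.
\end{theorem}

\subsection{Convergence of the frozen boundary}

\begin{proposition}\label{prop:main}
Let $0<\ep<\st/2$, and suppose that the interaction is non-binding on $J=[\ep/\st,1-\ep/\st]$. Then for $p\in J$ the number $\psi(p)=\psi_h(p)$ is the same for all $h\in\cM$. The concave function
\begin{equation}\label{eq:f}
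\ff(t)=\min\Big(w(t),\ \min_{p\in J}\big(\psi(p)+pt\big)\Big)
\end{equation}
belongs to $\mathcal C$ and satisfies \eqref{eq:out} and \eqref{eq:in}. Moreover,
\begin{equation}\label{eq:facet}
\min(\ff,w-\ep)\le f_h\le\ff\qquad\text{for all }h\in\cM.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: all minimizers have the same supporting lines.} Let $p\in J$, $\delta\in(0,1)$, $\kappa=c_1\delta^7$ and $u\ge\max(0,\sa-p\st)$. We claim that for $h\in\cM$,
\begin{equation}\label{eq:nondeg}
\max_t h(t,pt+u)\le\kappa/2\quad\Longrightarrow\quad\psi_h(p)\le u+6\delta .
\end{equation}
If the conclusion fails, then $h>2\eta$ at some point of the line $pt+u+6\delta$, for some $\eta>0$. The event $\|h_N-h\|_\infty<\min(\kappa/2,\eta)$ is then contained in the event of \eqref{eq:macro}, with $Nu$ in place of $u$. This contradicts \eqref{eq:M2}.

Now let $h,h'\in\cM$. By convexity, $h''=(1-s)h+sh'$ belongs to $\cM$ for $s\in(0,1)$. On the line $pt+\psi_h(p)$ we have $h''\le s\scc$. On the other hand, $f_{h''}\ge f_{h'}$. Taking $s$ small in \eqref{eq:nondeg} gives $\psi_{h'}(p)\le\psi_h(p)+6\delta$. Since $\delta$ is arbitrary and the roles of $h,h'$ can be exchanged, $\psi_h(p)=\psi_{h'}(p)$.

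\smallskip\noindent\textbf{Step 2: the facet boundary has no dents.} Let $h\in\cM$ and $p\in J$. Suppose that $f_h$ touches the line $pt+\psi(p)$ at times $t_1<t_2$. We show that it coincides with this line on $[t_1,t_2]$.

If not, there are $t_0\in(t_1,t_2)$ and $\delta\in(0,1)$ with $f_h(t_0)<pt_0+\psi(p)-2\delta$. Fix a small $\eta<\delta/4$. Then choose $0<\alpha\le\eta^3$ such that $h(t_k,f_h(t_k)-\eta)>2\alpha$ for $k=1,2$. Put $K=\lfloor\alpha N\rfloor$ and $\ell(t)=pt+N\psi(p)$. On the event $G=\{\|h_N-h\|_\infty<\eta\alpha\}$:
\begin{itemize}
\item paths with index greater than $\eta\alpha N$ stay weakly below $\ell$, and lie at least $2\delta N$ below it at time $Nt_0$;
\item the first $K$ paths lie above $\ell-\eta N$ at times $Nt_1$ and $Nt_2$.
\end{itemize}
Round these three times to integers, which changes heights relative to $\ell$ by at most one.

Condition on all points except those with $i\le K$ and $Nt_1<t<Nt_2$. If the conditioning is compatible with $G$, choose $\omega^0\in G$ consistent with it. We obtain a frame with the $n=K$ pieces $(i,[Nt_1,Nt_2])$. At most $\eta\alpha N$ of them are high, so $\sum_\pi d_\pi\le C\eta KN$.

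A fixed point close to a free point either belongs to one of the paths $K+1,\dots,K+2L$, or belongs to one of the first $K$ paths at a time within $L$ of $Nt_1$ or $Nt_2$. Hence $\cI\le CN$ for every filling. On $G$, at least $K/2$ pieces deviate by $\delta N$. Proposition \ref{prop:key} with $g=2L\lceil\eta^{-2}\rceil$ bounds the conditional probability of $G$ by
\[
\exp\big(CN+(C\eta-c\delta^2)KN\big).
\]
For $\eta$ small in terms of $\delta$, this contradicts \eqref{eq:M2}.

\smallskip\noindent\textbf{Step 3: proof of \eqref{eq:facet}.} The bound $f_h\le\ff$ is immediate, and it shows that $\ff\in\mathcal C$. For the other bound, fix $t\in(0,\st)$. Take a supporting line at $t$ of the concave envelope of $f_h$, with slope $p\in[0,1]$. It touches $f_h$ at times $t_1\le t\le t_2$. There are three cases.
\begin{itemize}
\item If $p\in J$, Step 2 gives $f_h(t)=\psi(p)+pt\ge\ff(t)$.
\item If $p>1-\ep/\st$, then $f_h(t_2)\ge pt_2$. So $f_h(t)\ge pt_2-(t_2-t)\ge t-\ep$.
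\item If $p<\ep/\st$, then $f_h(t)\ge f_h(t_1)\ge\sa-p(\st-t_1)\ge\sa-\ep$.
\end{itemize}
In each case $f_h(t)\ge\min(\ff(t),w(t)-\ep)$.

\smallskip\noindent\textbf{Step 4: the microscopic boundary.} Every $h\in\cM$ vanishes on the line $pt+\psi(p)$ for $p\in J$. By \eqref{eq:M1}, we have $\cK(N\psi(p))\le\kappa N$ outside an event of probability $e^{-cN^2}$. By \eqref{eq:micro}, it follows that
\[
X_N(t)\le pt+\psi(p)+6\delta\qquad\text{for all }t,
\]
outside an event of probability $e^{-cN}$. Apply this to a finite $\delta$-net of slopes in $J$. Since $\psi$ is Lipschitz, $X_N\le w$ and $\delta$ is arbitrary, we obtain \eqref{eq:out}.

Finally, put $\phi=\min(\ff,w-\ep)-\delta$. By \eqref{eq:facet}, the continuous function $(h,t)\mapsto h(t,\phi(t))$ is positive on the compact set $\cM\times[0,\st]$. By \eqref{eq:M1}, we have $h_N(t,\phi(t))>0$ for all $t$, outside an event of probability $e^{-cN^2}$. This is \eqref{eq:in}.
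\end{proof}

\subsection{Proofs of Theorems \ref{thm:weak} and \ref{thm:plaq}}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
We may assume that $\ep$ is small. By Propositions \ref{prop:nb}(1) and \ref{prop:main}, it remains only to bound $\|\ff-\ff_0\|_\infty$.

Take $\delta=\ep/6$ and $\kappa=c_1\delta^7$, which do not depend on $V$. Choose $0<\kappa'\le\kappa/2$ such that $h_0(t,\ff_0(t)-\ep)>\kappa'$ for all $t$. The density of $\PP_N$ with respect to the uniform measure is at most $e^{C\|V\|N^2}$. Compare \eqref{eq:M1} for the uniform measure with \eqref{eq:M2} for $\PP_N$. If $\|V\|$ is small enough, this shows that every $h\in\cM$ is within $\kappa'$ of $h_0$. In particular $\ff\ge f_h\ge\ff_0-\ep$.

For the upper bound, \eqref{eq:nondeg} gives $\psi(p)\le\psi_{h_0}(p)+\ep$ for $p\in J$. By \eqref{eq:facet}, the function \eqref{eq:f} for $V=0$ is at most $\ff_0+\ep$. Hence $\ff\le\ff_0+2\ep$.
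\end{proof}

For the plaquette model, let $Z_m=\sum e^{\lambda F}$ denote the partition function with $m$ paths, keeping the other two side lengths fixed. Let $\operatorname{kinks}(y)$ be the number of kinks of a path $y$. Deleting the top path can only unblock kinks of the remaining paths. So for $\lambda\ge0$ and any set $S$ of paths,
\begin{equation}\label{eq:delete}
\PP_N(x_1\in S)\le\frac{Z_{M-1}}{Z_M}\sum_{y\in S}e^{\lambda\operatorname{kinks}(y)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:plaq}]
\textbf{Step 1: convergence.} For $\lambda\ge-1/7$, Proposition \ref{prop:main} applies with every small $\ep$. By \eqref{eq:facet}, the resulting concave function is within $\ep$ of $f_h$ for each $h\in\cM$. Letting $\ep\to0$ shows that $\ff_\lambda:=f_h$ is concave and independent of $h$. It also gives \eqref{eq:out} and \eqref{eq:in} with $\ep=0$.

Since $\ff_0(\sa)<\sa$, Theorem \ref{thm:weak} shows that $\ff_\lambda(\sa)<\sa$ for $|\lambda|\le\lambda_*$, for some $\lambda_*\in(0,1/7]$. It remains to prove this inequality for all $\lambda\ge0$.

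\smallskip\noindent\textbf{Step 2: there are many flippable plaquettes.} Let $\mathbb E'_\lambda$ denote expectation for the model with $M-1$ paths. We claim that $\mathbb E'_\lambda F\ge cN^2$ for $\lambda\ge0$. The derivative of the left side in $\lambda$ is a variance, so it suffices to treat $\lambda=0$.

Cut the hexagon along lattice lines in two directions, at spacing $k$. The lozenges crossing these lines can be chosen in at most $e^{CN^2/k}$ ways. Given them, the rest of the hexagon splits into simply connected regions of area $O(k^2)$. The tilings of such a region are connected by flips \cite{Thu}. So if a region has more than one tiling, each of its tilings contains a flippable plaquette. The entropy of the uniform measure is therefore at most
\[
CN^2/k+Ck^2\,\mathbb E'_0F .
\]
By MacMahon's formula this entropy is at least $cN^2$. Taking $k$ large proves the claim.

\smallskip\noindent\textbf{Step 3: inserting a path.} Take a tiling with $M-1$ paths. Choose a path with the largest number $q$ of unblocked peaks. Rotation by $180^\circ$ exchanges peaks and valleys, so $\mathbb E'_\lambda q\ge\mathbb E'_\lambda F/(2M)\ge cN$.

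Insert a copy of this path immediately below it, shifting all lower paths down by one. This leaves $F$ unchanged: the upper copy keeps the unblocked valleys, and the lower copy keeps the unblocked peaks. Now flip any subset of the $q$ unblocked peaks of the lower copy. Each flip changes $F$ by at most $6$. A tiling with $M$ paths arises in at most $M$ ways from this procedure. By Jensen's inequality,
\[
\frac{Z_M}{Z_{M-1}}\ge\frac1M\,\mathbb E'_\lambda\big[(1+e^{-6\lambda})^q\big]\ge e^{cN}
\]
for large $N$, with $c=c(\lambda)>0$.

If $X_N(\sa)>\sa-\delta$, then $x_1$ has fewer than $\delta N$ flat steps before time $\sa N$ and fewer than $\delta N$ up steps after it. The total weight of such paths is at most $e^{\varrho(\delta)N}$, where $\varrho(\delta)\to0$ as $\delta\to0$. By \eqref{eq:delete}, the probability of this event tends to zero for small $\delta$. Hence $\ff_\lambda(\sa)<\sa$.
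\end{proof}

\subsection{Proof of Theorem \ref{thm:ldp}}
We use the standard sample path large deviation estimate for a two-state chain; see \cite[Sections 3.1 and 5.1]{DZ} for the method. Give a path $y$ the weight $e^{\lambda\operatorname{kinks}(y)}$. For $f\in\mathcal C$, consider the paths on $[Nt_-,Nt_+]$ that join the rounded endpoints of $Nf(\cdot/N)$ and stay within $\delta N$ of this curve. Their total weight is
\begin{equation}\label{eq:mog}
\exp\Big(N\int_{t_-}^{t_+}\sigma(f')\,dt+No(1)\Big)\qquad\text{as }N\to\infty\text{ and then }\delta\to0 .
\end{equation}
Indeed, by \eqref{eq:chain} and \eqref{eq:hit}, the paths with $m$ steps and slope $p$ have total weight $e^{m\sigma(p)+o(m)}$. One then cuts $[t_-,t_+]$ into short intervals and uses that $\sigma$ is concave and continuous on $[0,1]$.

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
Write $r_N=N^{-1}\log(Z_{M-1}/Z_M)$. By \eqref{eq:delete} and \eqref{eq:mog}, for every $f\in\mathcal C$,
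\begin{equation}\label{eq:ldpup}
\lim_{\delta\to0}\limsup_{N\to\infty}\Big(\frac1N\log\PP_N(\|X_N-f\|_\infty<\delta)-r_N\Big)\le\mathcal L(f).
\end{equation}

Now let $f\ge\ff_\lambda$, and put $f^\eta=\min(f+\eta,w)$ for $\eta>0$. The function $w-f$ is nondecreasing on $[0,\sa]$ and nonincreasing on $[\sa,\st]$. So $\{f^\eta<w\}$ is an interval $(t_-,t_+)$, possibly empty. By dominated convergence, $\mathcal L(f^\eta)\to\mathcal L(f)$ as $\eta\to0$.

Consider paths $y$ that follow the upper boundary of the hexagon outside $[Nt_-,Nt_+]$, and stay within $\eta N/2$ of $Nf^\eta(\cdot/N)$ inside this interval. By \eqref{eq:mog}, their total weight is at least $e^{N\mathcal L(f^\eta)-o(N)}$.

With probability at least $1/2$, all paths of the model with $M-1$ paths lie below $N(\ff_\lambda(\cdot/N)+\eta/4)$. On this event any such $y$ can be placed on top of them. Apart from a possible kink at the corner of the hexagon, $y$ has kinks only where it is far from the other paths. Therefore $F$ increases by $\operatorname{kinks}(y)+O(1)$. Letting $\eta\to0$, we find for every $\delta>0$ that
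\begin{equation}\label{eq:ldplow}
\liminf_{N\to\infty}\Big(\frac1N\log\PP_N(\|X_N-f\|_\infty<\delta)-r_N\Big)\ge\mathcal L(f).
\end{equation}

Take $f=\ff_\lambda$ in \eqref{eq:ldpup} and \eqref{eq:ldplow}. The probabilities tend to one by Theorem \ref{thm:plaq}, so $r_N\to-\mathcal L(\ff_\lambda)$. This gives matching local bounds at every $f\ge\ff_\lambda$. At any other $f$, the bound \eqref{eq:in} with $\ep=0$ shows that a small neighborhood has probability at most $e^{-cN^2}$. Since $\mathcal C$ is compact, these local bounds imply the large deviation principle with a good rate function.
\end{proof}

\end{document}
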